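\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{fact}[theor]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\acl}{\mathrm{acl}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\su}{\mathrm{SU}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\meq}{^{\mathrm{eq}}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcS}{\mathcal{S}}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}%
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\title[Reducts of simple homogeneous structures]
{Simple homogeneous structures have finitely many reducts}
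\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thomas conjectured that a countable homogeneous structure with a finite relational vocabulary has only
finitely many reducts, up to interdefinability. We prove this for every such structure whose theory is simple.
There is no restriction on the arity, the SU-rank or the number of constraints.
The conclusion extends to every structure which is interpretable in a simple homogeneous structure.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Call a structure {\em homogeneous} if it is countably infinite, its vocabulary is finite and relational, and all
isomorphisms between its finite substructures extend to automorphisms.
Lachlan's theory \cite{Lach} describes the stable homogeneous structures, and one would like a comparable
understanding of the simple ones. This class contains the random graph, the random hypergraphs, the random tournament
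and, already with one ternary symbol, uncountably many other structures \cite{KopTer}.
Work on it has concentrated on the geometry of forking.
Koponen proved that dependence is trivial and the SU-rank finite in the binary case (see \cite{KopBin}) and in the ternary
supersimple case \cite{KopPre}. Baldwin, Freitag and Mutchnik \cite{BFM} then proved in all arities that simple
homogeneous structures are supersimple of finite rank and 1-based.
It remains to see which global finiteness properties follow from this local picture.

The best known finiteness problem about homogeneous structures is the conjecture of Thomas \cite{Tho91} from 1991.
It says that such a structure has only finitely many reducts or, equivalently, that its automorphism group has only finitely
many closed supergroups; see \cite[Section~8]{Cam26} for a recent account.
The cases in the literature are of two kinds. In the first, all reducts of a given structure are listed.
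This has been done, among others, for the rational order \cite{Cam76}, the random graph \cite{Tho91},
the random hypergraphs \cite{Tho96}, the random partial order \cite{PPPPS}, the random ordered graph \cite{BPP}
and the Henson digraphs \cite{AK}.
In the second, finiteness comes from a classification of a whole class of structures.
Examples are the classes of slow orbit growth studied by Bodirsky and Bodor \cite{BB, Bod24, Bod25} and
Simon's primitive NIP structures of rank one \cite{Sim}. All these classes consist of NIP structures,
whereas every unstable simple structure has the independence property.

We prove Thomas's conjecture for all simple homogeneous structures (Theorem~\ref{main}), and deduce the same conclusion for
everything interpretable in them (Corollary~\ref{interpretable}). Neither the structures nor their reducts are listed in the proof.

The idea is as follows. Suppose that an automorphism of one reduct changes a type of another.
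We replace it by a map whose effect is concentrated: it changes the type of a tuple only if the algebraic closure
of the tuple contains a certain finite set $C$ of imaginaries. If $C$ is small, the map is given by one of finitely many rules.
If $C$ is large, the map can be applied independently at so many places that the structure would have too many types.
In order to concentrate a map we need a substitute for free amalgamation. The independence theorem provides one, after
finitely many labels have been attached to the tuples of each length.

Several ingredients come from earlier work. The use of the Ne\v{s}et\v{r}il--R\"odl theorem to study reducts is due to Thomas \cite{Tho91},
and our rules are a form of the canonical functions with constants of Bodirsky, Pinsker and Tsankov \cite{BPT}.
Coordinates for $\omega$-categorical structures with trivial dependence go back to \cite{Djo}.
That failures of higher amalgamation can be repaired by adding finite data is, for stable theories, a theme of Hrushovski \cite{Hru}.
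The counting argument resembles the type counting in \cite{CPT}.

Section~\ref{prelim} collects the background. Section~\ref{results} states the results and reduces them to three propositions,
which are proved in Sections~\ref{secframe}, \ref{seclocal} and~\ref{seccount}.

\section{Preliminaries}\label{prelim}

\noindent
We use standard facts about simple theories, for which see \cite{Kim, Wag}.
Throughout, $\mcM$ is a simple homogeneous structure with universe $M$, and $r \geq 2$ bounds the arities of its symbols.
Then $\mcM$ is $\omega$-categorical and saturated, and it eliminates quantifiers.
So the type of a tuple from $M$ is determined by the types of its subtuples of length at most $r$, and there is $\kappa$ such that
\begin{equation}\label{fewtypes}
\text{for every $n \geq 1$ there are at most } 2^{\kappa n^r} \text{ complete $n$-types over } \emptyset.
\end{equation}
By $\omega$-categoricity, the algebraic closure of a finite set meets each sort in a finite set, and over a finite set there are only
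finitely many Lascar strong types in given finitely many variables.

A {\em reduct} of $\mcM$ is a structure $\mcN$ with universe $M$ whose relations are $\emptyset$-definable in $\mcM$.
Interdefinable reducts are identified, so a reduct is determined by its automorphism group. We regard $\mcN\meq$ as a part of $\mcM\meq$.
The symbols $\tp$, $\equiv$, $\acl$, $\su$ and $\ind$ refer to $\mcM\meq$, unless they carry the index $\mcN$, in which case they refer to $\mcN\meq$.
A map $f : M \to M$ is {\em $\mcN$-elementary} if $f(\bar a) \equiv^\mcN \bar a$ for all tuples $\bar a$.

\begin{fact}[The independence theorem]\label{IT}
In a simple theory, suppose that $u_0$ and $u_1$ have the same Lascar strong type over $B$, and that
$u_0 \ind_B A_0$, $u_1 \ind_B A_1$ and $A_0 \ind_B A_1$.
Then there is $u$ such that $u \equiv_{BA_0} u_0$, $u \equiv_{BA_1} u_1$ and $u \ind_B A_0A_1$.
\end{fact}

\begin{fact}[\cite{BFM}]\label{koponen}
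The theory of $\mcM$ is supersimple with finite SU-rank and 1-based. It is also trivial:
three imaginaries which are pairwise independent over a set are independent over that set.
\end{fact}

\noindent
Triviality follows from the other properties by \cite{Mac, DK}, as pointed out in the introduction of \cite{KopPre}.
We let $d$ be the largest SU-rank of an element of $M$.

A {\em closed set} is the algebraic closure, with imaginaries, of a finite tuple. We often confuse a closed set with a tuple that generates it.
In a supersimple theory of finite rank the closed sets form a lattice, and its join-irreducible members (not counting the least closed set) will be called {\em coordinates}.
We let $J(a)$ be the set of coordinates which are included in $\acl(a)$.
A {\em triangle over $e$} consists of three closed sets which properly include the closed set $e$ and are pairwise independent over $e$,
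each being included in the closure of the other two.

\begin{lem}\label{coordinates}
Suppose that a theory is supersimple with finite SU-rank, is 1-based and has no triangle. Then for all imaginaries $a, b, c$:
\begin{itemize}
\item[(i)] $|J(a)| \leq \su(a)$ and $J(ab) = J(a) \cup J(b)$;
\item[(ii)] $a \in \acl(b)$ if and only if $J(a) \subseteq J(b)$;
\item[(iii)] $a \ind_c b$ if and only if $J(a) \cap J(b) \subseteq J(c)$.
\end{itemize}
\end{lem}

\begin{proof}
Chains of closed subsets of $\acl(a)$ have length at most $\su(a)$. By 1-basedness, $a \ind_c b$ holds if and only if
$\acl(ac) \cap \acl(bc) = \acl(c)$, and the lattice of closed sets is modular.
A modular lattice which is not distributive contains the five-element diamond, and this would give a triangle.
So the closed subsets of $\acl(abc)$ form a distributive lattice of finite length, and Birkhoff's representation theorem gives (i)--(iii).
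\end{proof}

\noindent
By Fact~\ref{koponen} the lemma applies to $\mcM$. By~(i), every coordinate $p$ belongs to $J(m)$ for some $m \in M$, so $|J(p)| \leq d$.

A relational structure is {\em irreducible} if any two of its points occur together in a related tuple.
For a linearly ordered structure the order is ignored in this definition.

\begin{fact}[Ne\v{s}et\v{r}il and R\"odl \cite{NR77, NR83}]\label{NR}
Let $A$ and $B$ be finite linearly ordered structures with a finite relational vocabulary and let $k < \omega$.
There is a finite linearly ordered structure $C$ such that every $k$-colouring of the copies of $A$ in $C$ is constant
on the copies of $A$ in some copy of $B$, and such that (ignoring the orders) every irreducible substructure of $C$ embeds into $B$.
\end{fact}

\noindent
A {\em $j$-dimensional array} over a set is a map from a product $[n_1] \times \dots \times [n_j]$ to that set, where $[n] = \{1, \ldots, n\}$ and all $n_k \geq 1$.
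An embedding of arrays is a tuple of increasing maps, one in each direction, which preserves the entries.

\begin{lem}\label{selection}
Consider one of the following classes, with its embeddings.
\begin{itemize}
\item[(a)] The finite linearly ordered structures whose irreducible substructures embed into a given structure $\Omega$, where each finite substructure of $\Omega$ involves only finitely many symbols.
\item[(b)] The members of such a class which have a fixed member as an initial segment; embeddings fix this segment.
\item[(c)] The $j$-dimensional arrays over a given set.
\end{itemize}
Suppose that each member $W$ is assigned a finite nonempty set $F(W)$ and each embedding $W' \to W$ a restriction map $F(W) \to F(W')$, functorially.
Then one can choose an element of each $F(W)$ so that the choices are compatible with all restriction maps.
\end{lem}

\begin{proof}
Each class has the joint embedding property and the Ramsey property. For~(a) the latter is Fact~\ref{NR}.
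For~(b), code the relations with points of the initial segment by new symbols.
For~(c), view an array as a complete $j$-partite structure with labelled transversals, apply Fact~\ref{NR}, and turn the resulting structure $C$ into an array indexed by $C^j$, filling in missing entries arbitrarily.

Given finitely many members, embed them into one member $B$ and let $C$ be a Ramsey witness for $B$ and all of them at once.
Fix an element of $F(C)$ and colour every copy by the restriction of this element. A monochromatic copy of $B$ yields compatible choices for the given members.
Now use compactness.
\end{proof}

\section{Main results and their relationships}\label{results}

\begin{theor}\label{main}
Every simple homogeneous structure has only finitely many reducts.
Equivalently, its automorphism group lies in only finitely many closed subgroups of the symmetric group of its universe.
\end{theor}

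\begin{cor}\label{interpretable}
Let $\mcM'$ be interpretable, possibly with parameters, in a simple homogeneous structure.
Then $\mcM'$ has only finitely many reducts, and each of them is interdefinable with a structure with a finite vocabulary.
\end{cor}

\begin{proof}
Naming the parameters, and the relations in which they take part, by new relation symbols preserves simplicity and homogeneity.
So suppose that $\mcM'$ is interpreted in $\mcM$ by a surjection $g : X \to M'$, where $X \subseteq M^k$ is $\emptyset$-definable.
Replacing $X$ by $X \times M$, we may assume that all fibres of $g$ are infinite.
Give $M^k$ one relation for every atomic formula in the entries of $r$ many $k$-tuples. The resulting structure is simple and homogeneous.
A reduct $\mcN'$ of $\mcM'$ gives a reduct of it, whose relations are $X$, the kernel of $g$ and the preimages of the relations of $\mcN'$.
As the fibres have the same cardinality, the automorphisms of this reduct induce exactly $\Aut(\mcN')$ on $M'$.
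So the first statement follows from Theorem~\ref{main}.
For the second, the reducts generated by the definable relations of $\mcN'$ of arity at most $n$ form a chain, which must stabilize.
\end{proof}

\noindent
We now introduce the notions used in the proof of Theorem~\ref{main}.
Let $\Omega$ be the (countable) set of coordinates of $\mcM$. For finite $s \subseteq \Omega$, fix a tuple $e_s$ which lists the elements $m \in M$ with $J(m) = s$.
These tuples have bounded length, and $e_s$ is empty if $|s| > d$.
For any family of tuples $a = (a_s)$ indexed by sets, we write $a(X)$ for $(a_s)_{s \subseteq X}$.

\begin{defin}\label{defframe}
(i) A {\em labelling} is a relational structure on $\Omega$ in which every nonempty tuple of distinct points satisfies exactly one symbol, its {\em label}, and other tuples satisfy none.
We require that if two tuples have the same label, then the map $\varphi$ between them is an isomorphism and $(e_s)_s \equiv (e_{\varphi(s)})_s$, where $s$ ranges over the subsets of the first tuple.

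(ii) Given a labelling, a {\em diagram} is a finite structure $W$ all of whose irreducible substructures embed into $\Omega$.
These substructures (including the empty one) are called {\em cliques}. Two distinct points are {\em adjacent} if they form a clique. So the cliques are the sets of pairwise adjacent points.

(iii) An {\em $\mcN$-realization} of $W$ is a family of tuples $a_s$, indexed by the cliques of $W$, such that
$(a_s)_{s \subseteq Z} \equiv^\mcN (e_{\varphi(s)})_{s \subseteq Z}$ for every clique $Z$ and every embedding $\varphi : Z \to \Omega$.

(iv) A {\em frame} is a labelling with finitely many labels of each length, such that every diagram has an $\mcM$-realization.
\end{defin}

\noindent
Types alone need not give a frame. Let $\mcM$ be the reduct of the random graph which records whether a triple spans an odd number of edges.
An octahedron with exactly one odd face cannot be realized in $\mcM$. The obstacle disappears when pairs are labelled as edges or non-edges of the original graph.

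\begin{prop}\label{propframe}
There is a frame.
\end{prop}

\noindent
For the rest of this section we fix a frame.

\begin{defin}
(i) Let $C$ be a linearly ordered clique. An {\em $\mcN$-rule over $C$} assigns, to every linearly ordered diagram $W$ with $C$ as an initial segment,
the complete $\mcM$-type of an $\mcN$-realization of $W$, compatibly with all order-preserving embeddings over $C$.

(ii) Let $\mcN_1, \mcN_2$ be reducts and let $C \subseteq \Omega$ be finite. A {\em defect from $\mcN_1$ to $\mcN_2$ concentrated on $C$} is an $\mcN_1$-elementary map $f : M \to M$
which is not $\mcN_2$-elementary, but satisfies $f(\bar a) \equiv^{\mcN_2} \bar a$ whenever $C \not\subseteq J(\bar a)$.
\end{defin}

\noindent
An $\mcM$-type is determined by its restrictions to $r$ variables, so a rule over $C$ is determined by its values on diagrams with at most $|C| + rd$ points.
Hence there are only finitely many rules over $C$, even when $\mcN$ is allowed to vary.

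\begin{prop}\label{proplocal}
Suppose that every $\mcN_1$-rule over a clique with at most $n$ points is an $\mcN_2$-rule, and that $\Aut(\mcN_1) \not\subseteq \Aut(\mcN_2)$.
Then there is a defect from $\mcN_1$ to $\mcN_2$ which is concentrated on a set with more than $n$ points.
\end{prop}

\begin{prop}\label{propcount}
{\rm (i)} The theory of every reduct $\mcN$ satisfies the hypotheses of Lemma~\ref{coordinates}, and $\su_\mcN(m) \leq d$ for all $m \in M$.
Write $J_\mcN(a)$ for the set of coordinates of $a$ in $\mcN$, and put $\rho_\mcN(\bar a) = |J_\mcN(\bar a)|$.

{\rm (ii)} Suppose that $\rho_{\mcN_1}$ and $\rho_{\mcN_2}$ agree on all tuples from $M$ of length at most $d+1$.
If a defect from $\mcN_1$ to $\mcN_2$ is concentrated on $C$, then $|C| \leq rd^2$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
To a reduct $\mcN$ associate the restriction of $\rho_\mcN$ to tuples of length at most $d+1$ and, for each ordered clique $C$ with at most $rd^2$ points, the set of $\mcN$-rules over $C$.
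There are only finitely many possibilities for these data, since $\rho_\mcN(\bar a)$ depends only on $\tp(\bar a)$ and there are finitely many such $C$ up to isomorphism.
If $\mcN_1$ and $\mcN_2$ have the same data, then Propositions~\ref{proplocal} and~\ref{propcount} give $\Aut(\mcN_1) \subseteq \Aut(\mcN_2)$. By symmetry, $\mcN_1 = \mcN_2$.
\end{proof}

\section{Proof of Proposition~\ref{propframe}: merging labels}\label{secframe}

\noindent
We begin with a separate label for every tuple and merge the labels, one length at a time.
In this section we work in a large saturated elementary extension of $\mcM$.

A {\em family on $X$} is a collection $a = (a_s)$ of finite tuples of real elements indexed by the finite subsets of $X$; tuples which are not mentioned are empty.
It is {\em independent} if the sets
\[
\nu(s) = J(a_s) \setminus \bigcup_{t \subsetneq s} J(a_t)
\]
are pairwise disjoint. Since $J(a(Y)) = \bigcup_{s \subseteq Y} \nu(s)$, an independent family satisfies $a(Y) \ind_{a(Y \cap Y')} a(Y')$ for all $Y, Y' \subseteq X$.
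If independent families on $X$ and on $X'$ coincide on $X \cap X'$ and are independent from each other over this common part, then their union is an independent family.
So two independent families which have the same type on $X \cap X'$ can be {\em glued}, by replacing one of them with a suitable conjugate.

We first make the family $e$ independent. Enumerate $\Omega$, and for each $p \in \Omega$ choose a real element $w_p$ such that $p \subseteq \acl(w_p)$
and $w_p$ is independent over $p$ from $M$ and all earlier choices. Append $w_p$ to $e_{J(p)}$.
Now $\nu(J(p)) = \{p\} \cup (J(w_p) \setminus J(p))$ and all other sets $\nu(s)$ are empty, so $e$ is independent.
In particular the type of $e(s)$ tells whether something was appended to $e_s$. Hence a frame for the enlarged tuples is a frame for the original ones.
For the rest of the section, $e$ is the enlarged family.

\begin{lem}\label{stages}
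There are labellings $\lambda_1, \lambda_2, \ldots$ such that for every $j$:
\begin{itemize}
\item[(a)] $\lambda_j$ has finitely many labels of each length less than $j$, and distinct tuples of length at least $j$ have distinct labels;
\item[(b)] $\lambda_{j+1}$ differs from $\lambda_j$ only on $j$-tuples;
\item[(c)] every $\lambda_j$-diagram has an independent $\mcM$-realization.
\end{itemize}
\end{lem}

\noindent
Proposition~\ref{propframe} follows by labelling the $n$-tuples as $\lambda_{n+1}$ does, because a diagram with $n$ points is then a $\lambda_{n+1}$-diagram.

The labelling $\lambda_1$ is determined by~(a). A $\lambda_1$-diagram is a graph $W$ with a map $\varphi : W \to \Omega$ which separates adjacent points.
For~(c) we may add edges and assume that any two points with different images are adjacent.
If $\varphi$ is injective we use $e$. If $\varphi(u) = \varphi(u')$ with $u \neq u'$, we take a realization of $W \setminus \{u'\}$, by induction, and glue it to a copy of itself in which $u'$ replaces $u$.

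Now suppose that $\lambda = \lambda_j$ has been constructed. By~(c) and Lemma~\ref{selection}(a) we can assign to every ordered $\lambda$-diagram $W$ the type $\pi(W)$ of an independent realization of $W$,
compatibly with embeddings.

The {\em shape} of a $j$-tuple $\ell$ of distinct points of $\Omega$ consists of the labels of its shorter subtuples and the length of $e_\ell$. There are finitely many shapes.
From now on an {\em array} is a $j$-dimensional array whose entries are $j$-tuples of one shape. A single $j$-tuple is an array with one cell.
Arrays are compared only if they have the same size $[n_1] \times \dots \times [n_j]$ and the same shape.

A {\em pattern} is a finite ordered graph $P$, partitioned into possibly empty intervals $V_1 < \dots < V_j$, none of which contains an edge.
For an array $\Lambda$, let $P[\Lambda]$ be the following ordered $\lambda$-diagram.
Replace $V_k$ by $[n_k] \times V_k$, ordered lexicographically, with adjacency inherited from $P$.
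Label the cliques with fewer than $j$ points according to the shape, and give a clique $((i_1,u_1), \ldots, (i_j,u_j))$ the label of $\Lambda(i_1, \ldots, i_j)$.

\begin{defin}
Write $\Lambda \approx_0 \Lambda'$ if $\pi(P[\Lambda]) = \pi(P[\Lambda'])$ for every pattern $P$.
For $1 \leq i \leq j$, let $*$ denote concatenation of arrays in direction $i$.
Write $\Lambda \to_i \Lambda'$ if there is an infinite sequence $\Lambda_0 = \Lambda$, $\Lambda_1 = \Lambda'$, $\Lambda_2, \ldots$ such that
\[
\Lambda_\alpha * \Lambda_\beta \approx_{i-1} \Lambda * \Lambda' \quad \text{for all } \alpha < \beta.
\]
Let $\approx_i$ be the equivalence relation generated by $\to_i$.
\end{defin}

\begin{lem}\label{finiteclasses}
For $0 \leq i \leq j$, the relation $\approx_i$ refines $\approx_0$ and has finitely many classes on the arrays of a given size.
\end{lem}

\begin{proof}
Types are determined by their restrictions to $r$ variables, so $\approx_0$ can be tested on the finitely many patterns with at most $rj$ points.
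Let $i \geq 1$. By induction and Ramsey's theorem, every infinite sequence of arrays of one size and shape has two terms related by $\to_i$. So $\approx_i$ has finitely many classes.
If $\Lambda_0, \Lambda_1, \ldots$ witnesses $\Lambda_0 \to_i \Lambda_1$, then $\Lambda_0 * \Lambda_1 \approx_0 \Lambda_1 * \Lambda_2$ by induction. Restricting to the first halves gives $\Lambda_0 \approx_0 \Lambda_1$.
\end{proof}

\noindent
Define $\lambda_{j+1}$ by giving two $j$-tuples the same label if they are $\approx_j$-equivalent after every simultaneous permutation of their entries.
This is a labelling, as one sees by letting $P$ be a single clique with $j$ points in the definition of $\approx_0$. It satisfies (a) and~(b).

To prove~(c), fix a $\lambda_{j+1}$-diagram $W$ and order it linearly. For each clique $Z$ choose an embedding $\varphi_Z : Z \to \Omega$.
It is unique if $|Z| > j$. The difficulty is that two cliques $Z, Z'$ may meet in a set $s$ of exactly $j$ points, with $\varphi_Z(s) \neq \varphi_{Z'}(s)$.
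(Cliques are listed in increasing order.) We know only that $\varphi_Z(s) \approx_j \varphi_{Z'}(s)$.

\begin{defin}
A {\em scheme} consists of a finite set $X$, a map $p : X \to W$, a possibly empty tuple of variables $x_t$ for each $t \subseteq X$ such that $p(t)$ is a clique,
and for each clique $Z$ of $W$ a complete type in the variables $x_t$ with $p(t) \subseteq Z$.
A {\em solution} is an independent family which satisfies these types.
A solution of $X$ {\em admits} a scheme which extends $X$ if it can be extended to a solution of that scheme.
It is {\em maximal} if no solution of $X$ admits a strictly larger class of schemes.
\end{defin}

\noindent
Subsets of a scheme inherit schemes, and every independent family which is indexed as above is a solution of a unique scheme.
We identify solutions of the same type, so a scheme has finitely many solutions.
Hence for every solution there is a maximal one which admits everything that it admits.

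\begin{lem}\label{maximal}
{\rm (i)} Every solution $a$ of $X$ admits a scheme $E_a$ such that every solution of $X$ which admits $E_a$ admits everything that $a$ admits.

{\rm (ii)} The restriction of a maximal solution to a subset is maximal.
\end{lem}

\begin{proof}
(i) For each solution which fails to admit some scheme admitted by $a$, choose such a scheme and extend $a$ to it. Glue these finitely many extensions over $a$, and let $E_a$ be the scheme of the result.

(ii) Let $a$ be maximal and $X_0 \subseteq X$. Suppose that a solution $b$ of $X_0$ admits everything that $a(X_0)$ admits, and let $E$ be admitted by $b$.
Extend $b$ to $E_a$ and to $E$, and glue these extensions over $X_0$ to get $c$. Then $c(X)$ admits $E_a$, so by maximality $a$ admits everything that $c(X)$ admits.
In particular $a$ admits the scheme of $c$, so $a(X_0)$ admits $E$.
\end{proof}

\begin{defin}
Let $\mcS$ be a set of $j$-element cliques of $W$. An {\em $\mcS$-cover} is a finite ordered graph $D$ with a weakly increasing graph homomorphism $p : D \to W$ and,
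for each $j$-element clique $t$ of $D$, a $j$-tuple $\ell(t)$ of the same shape as $\varphi_{p(t)}(p(t))$.
We require that if $p(t) \notin \mcS$ and $t$ lies in a larger clique $t^+$, then $\ell(t) = \varphi_{p(t^+)}(p(t))$.

For a clique $Z$ of $W$, let $D_Z$ be the ordered $\lambda$-diagram on $p^{-1}(Z)$ in which a clique $t$ is labelled as $\varphi_Z(p(t))$,
unless $|t| = j$ and $p(t) \notin \mcS$, in which case it is labelled as $\ell(t)$.
We regard $D$ as the scheme given by the types $\pi(D_Z)$.
\end{defin}

\noindent
The requirement on $\ell(t)$ ensures that $D_Z$ is a $\lambda$-diagram. The types $\pi(D_Z)$ are compatible.
Indeed, if $Z' \subseteq Z$ then $D_{Z'}$ is a substructure of $D_Z$, unless $Z' \in \mcS$.
In that case the two structures on $p^{-1}(Z')$ have the form $P[\ell]$ and $P[\ell']$ with $\ell \approx_j \ell'$, and $\pi$ gives them the same type.

If $\mcS$ contains all $j$-element cliques, then $W$ is an $\mcS$-cover of itself, and a solution of it is an independent realization of $W$.
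So the next lemma completes the proof of Lemma~\ref{stages}.

\begin{lem}
Every $\mcS$-cover has a solution.
\end{lem}

\begin{proof}
We use induction on $|\mcS|$. If $\mcS = \emptyset$, then the $D_Z$ are substructures of a single ordered $\lambda$-diagram on $D$, and $\pi$ provides a solution.
Assume the lemma for $\mcS$, and let $D$ be an $(\mcS \cup \{s\})$-cover, where $s = \{v_1 < \dots < v_j\} \notin \mcS$.

Put $V_k = p^{-1}(v_k)$, so that $P = V_1 \cup \dots \cup V_j$ is a pattern.
Let $L$ consist of the points $x$ such that $p(x)$ is adjacent to all of $v_1, \ldots, v_j$, and let
\[
L_\ell = \{x \in L : \varphi_{s \cup \{p(x)\}}(s) = \ell\}.
\]
If $L_\ell$ is nonempty then $\ell \approx_j \varphi_s(s)$. For each clique $Z$ of $W$, the set $p^{-1}(Z)$ meets at most one $L_\ell$.
Partition $D \setminus (P \cup L)$ into sets $K_1, \ldots, K_j$, where $x \in K_i$ if $p(x)$ is adjacent to $v_1, \ldots, v_{i-1}$ but not to $v_i$.

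For an array $\Lambda$ with the shape of $\varphi_s(s)$, form $D[\Lambda]$ from $D \setminus L$ by replacing $P$ with $P[\Lambda]$.
Adjacency is inherited from $D$. So are the tuples $\ell(t)$, except when $p(t) = s$, in which case $\ell(t)$ is given by $\Lambda$.
This is an $\mcS$-cover, since $L$ has been removed. If $\ell \approx_j \varphi_s(s)$, then $D[\ell] \cup L_\ell$ is also an $\mcS$-cover, and its scheme is the one that $(D \setminus L) \cup L_\ell$ inherits from $D$.

For every cell of $\Lambda$, with entry $\ell$ say, attach a separate copy of $L_\ell$ to the copy of $D[\ell]$ in $D[\Lambda]$ which the cell determines.
The result is again an $\mcS$-cover, so it has a solution. Therefore $D[\Lambda]$ has a maximal solution whose restriction to each cell $D[\ell]$ admits $D[\ell] \cup L_\ell$.
By Lemma~\ref{maximal}(ii) these properties pass to subarrays. By Lemma~\ref{selection}(c) we can choose such a solution $\sigma(\Lambda)$ for every $\Lambda$, compatibly with embeddings of arrays.

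Let $X_i[\Lambda] = P[\Lambda] \cup K_1 \cup \dots \cup K_i$, and let $\sigma_i(\Lambda)$ be the restriction of $\sigma(\Lambda)$ to it. This is a maximal solution.
The scheme $X_i[\Lambda]$ depends only on the $\approx_0$-class of $\Lambda$: the entries of $\Lambda$ matter only for cliques $Z \supseteq s$, and for these $p^{-1}(Z) = P[\Lambda]$.

\medskip\noindent
{\bf Claim.} If $\Lambda \approx_i \Lambda'$, then $\sigma_i(\Lambda)$ and $\sigma_i(\Lambda')$ admit the same schemes.

\medskip\noindent
{\bf Proof of the claim.} For $i = 0$ the two solutions have the same type. Let $i \geq 1$. We may assume that $\Lambda \to_i \Lambda'$, witnessed by $\Lambda_0, \Lambda_1, \ldots$.
Write $X = X_i[\Lambda]$ as a disjoint union $B \cup U \cup K_i$, where $U = [n_i] \times V_i$.
Let $E = X \cup F$ and $E' = X \cup F'$ be the schemes which Lemma~\ref{maximal}(i) gives for $\sigma_i(\Lambda)$ and $\sigma_i(\Lambda')$, with $F$ and $F'$ disjoint.
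By maximality it suffices to find one solution of $X$ which admits both $E$ and $E'$.

We have $X_{i-1}[\Lambda * \Lambda'] = B \cup U_0 \cup U_1$, where $U_0$ and $U_1$ are copies of $U$.
The solution $\sigma_i(\Lambda * \Lambda')$ restricts to $\sigma_i(\Lambda)$ on $B \cup U_0 \cup K_i$ and to $\sigma_i(\Lambda')$ on $B \cup U_1 \cup K_i$.
Glue to it a solution of $E$ along the first of these sets and a solution of $E'$ along the second.
Let $Y$ be the scheme of the resulting family on $B \cup U_0 \cup U_1 \cup K_i \cup F \cup F'$. Thus $\sigma_{i-1}(\Lambda * \Lambda')$ admits $Y$.

Consider $\sigma(\Lambda_0 * \dots * \Lambda_n)$, which involves copies $U_0, \ldots, U_n$ of $U$.
If $n$ is large, there are $\alpha < \beta$ such that the tuples on $B \cup U_\alpha$ and on $B \cup U_\beta$ have the same Lascar strong type over the tuple on $B$.
Since $\Lambda_\alpha * \Lambda_\beta \approx_{i-1} \Lambda * \Lambda'$, the claim for $i-1$ shows that $\sigma_{i-1}(\Lambda_\alpha * \Lambda_\beta)$ admits $Y$.
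So $Y$ has a solution $y$ in which
\[
u_0 = y(B \cup U_0) \quad \text{and} \quad u_1 = y(B \cup U_1)
\]
have the same Lascar strong type over $y(B)$. As $y$ is an independent family, Fact~\ref{IT} and extension give $u$ such that
\[
u \equiv_{y(B \cup F)} u_0, \qquad u \equiv_{y(B \cup F')} u_1, \qquad u \ind_{y(B)} y(B \cup K_i \cup F \cup F').
\]
No clique of $W$ meets both $p(U)$ and $p(K_i)$. Hence $u$, placed on $B \cup U$, and $y(B \cup K_i)$ together form a solution of $X$.

To see that it admits $E$, take a conjugate of $y(B \cup U_0 \cup F)$ over $y(B \cup F)$ in which $u_0$ becomes $u$, independent from $y(B \cup K_i \cup F)$ over $u$ and $y(B \cup F)$.
By transitivity it is independent from $y(B \cup K_i \cup F)$ over $y(B \cup F)$. So the union of these two families is an independent family on $X \cup F$.
It solves $E$, because every set $p^{-1}(Z)$ avoids either $U$ or $K_i$.
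The same argument, with $u_1$ and $F'$, applies to $E'$. This proves the claim.

\medskip
Now $X_j[\ell] = D \setminus L$. By the claim for $i = j$, the solution $\sigma(\varphi_s(s))$ admits $(D \setminus L) \cup L_\ell$ for every $\ell$.
Gluing these extensions over $D \setminus L$ gives a solution of $D$.
\end{proof}

\section{Proof of Proposition~\ref{proplocal}: concentrating a defect}\label{seclocal}

\noindent
We return to the original tuples $e_s$ and a fixed frame. Choose $h \in \Aut(\mcN_1)$ and $\bar a$ with $h(\bar a) \not\equiv^{\mcN_2} \bar a$.
Let $S = J(\bar a)$, ordered in any way, so that $h$ changes the $\mcN_2$-type of $e(S)$.

Every ordered diagram with $S$ as an initial segment has an $\mcM$-realization $a$, and by homogeneity we can arrange that $a(S) = e(S)$.
Applying $h$ gives an $\mcN_1$-realization whose part on $S$ is $h(e(S))$.
By Lemma~\ref{selection}(b) there is an $\mcN_1$-rule $\Theta$ over $S$ such that $\Theta(S) = \tp(h(e(S)))$.

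Say that a clique $Z$ of a diagram is {\em wrong} for a rule if the rule does not give $Z$ the $\mcN_2$-type which Definition~\ref{defframe}(iii) prescribes.
Consider the pairs $(W, Z)$ where $W = S \cup Z$ is an ordered diagram with $S$ as an initial segment, and $Z$ is a clique which is wrong for $\Theta$.
One such pair is $(S, S)$.
The {\em core} of $(W,Z)$ is the least initial segment of $Z$ which contains $Z \cap S$ and all points of $Z$ that are adjacent to a point of $S \setminus Z$.
Choose $(W, Z)$, with core $C$, so that $(|Z \cap S|, |C|)$ is lexicographically least.

We define a rule $\Theta'$ over $C$. Given an ordered diagram $W'$ with $C$ as an initial segment, let $W''$ be the disjoint union over $C$ of $W'$ and the substructure $S \cup C$ of $W$.
No further relations are added, and the points of $W' \setminus C$ are placed after $S \cup C$.
Every clique of $W''$ lies in one of the two parts, so $W''$ is a diagram, with $S$ as an initial segment.
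Let $\Theta'(W')$ be the restriction of $\Theta(W'')$ to $W'$. Then $\Theta'$ is an $\mcN_1$-rule over $C$.

If $W' = Z$ then $W'' = W$, by the definition of the core. So $Z$ is wrong for $\Theta'$, and $\Theta'$ is not an $\mcN_2$-rule. By the assumption of the proposition, $|C| > n$.

\medskip\noindent
{\bf Claim.} Every clique which is wrong for $\Theta'$ includes $C$.

\medskip\noindent
{\bf Proof of the claim.} Let $Z' \subseteq W'$ be wrong. Then $(S \cup Z', Z')$, formed inside $W''$, is one of the pairs considered above.
We have $Z' \cap S \subseteq C \cap S = Z \cap S$, so equality holds by minimality. Hence $S \setminus Z' = S \setminus C$, and no point of $Z' \setminus C$ is adjacent to a point of this set.
So the core of $(S \cup Z', Z')$ is included in $Z' \cap C$. By minimality again, $C \subseteq Z'$. \hfill$\square$

\medskip
Since $Z$ is a clique we may regard it as a substructure of $\Omega$. Order $\Omega$ so that $Z$, with its given order, is an initial segment.
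The types $\Theta'(X)$, for finite $X$ with $Z \subseteq X \subseteq \Omega$, are compatible. By saturation they are all realized by one family $(a_s)_{s \subseteq \Omega}$ in $M$.
Each element of $M$ occurs exactly once in the family $e$, so we can define $f : M \to M$ by $f(e_s) = a_s$.
Every finite subset of $\Omega$ is a clique, so $f$ is $\mcN_1$-elementary. It changes the $\mcN_2$-type of $e(Z)$.
If $C \not\subseteq J(\bar b)$, then by the claim $f$ preserves the $\mcN_2$-type of $e(J(\bar b))$, which contains all entries of $\bar b$.
Thus $f$ is a defect concentrated on $C$, and Proposition~\ref{proplocal} is proved.

\section{Proof of Proposition~\ref{propcount}: dependence in reducts and a count of types}\label{seccount}

\noindent
Let $\mcN$ be a reduct of $\mcM$. It is simple and $\omega$-categorical.
Part~(i) of the next lemma is known (see N\"ubling \cite{Nub} and Lange \cite{Lan}), and for stable theories of finite rank the analogue of Lemma~\ref{onebased} is due to Evans, Pillay and Poizat \cite{EPP}.
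We give direct proofs for our setting.

\begin{lem}\label{transfer}
{\rm (i)} The theory of $\mcN$ is supersimple with finite SU-rank, and $\su_\mcN(m) \leq d$ for all $m \in M$.

{\rm (ii)} If $a, b, c \in \mcN\meq$ and $a \ind^\mcN_c b$, then there is $a' \equiv^\mcN_{bc} a$ such that $a' \ind_c b$.
\end{lem}

\begin{proof}
(i) We show by induction on $n$ that if a formula $\psi(x, c)$ of $\mcN$ has a completion over $c$ of rank at least $n$ in $\mcN$, then it has one in $\mcM$.
For the step, take $\psi'(x, c')$, with $c'$ extending $c$, which implies $\psi(x,c)$, divides over $c$ in $\mcN$ and has a completion of rank at least $n-1$ in $\mcN$.
From a sequence which witnesses the dividing, extract one which is indiscernible over $c$ in $\mcM$. If $c''$ is a term of it, then $c'' \equiv^\mcN_c c'$ and $\psi'(x, c'')$ divides over $c$ in $\mcM$.
Now apply the induction hypothesis to $\psi'(x, c'')$.

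(ii) Sequences which are indiscernible in $\mcM$ are indiscernible in $\mcN$. So $\tp_\mcN(a/bc)$ does not divide over $c$ in $\mcM$, and hence has a nonforking completion.
\end{proof}

\begin{lem}\label{onebased}
The theory of $\mcN$ is 1-based.
\end{lem}

\begin{proof}
Let $\cb(a/b)$ denote the closure of the canonical base of the strong type of $a$ over $b$, computed in $\mcN$.
Suppose that $\cb(a/b) \not\subseteq \acl_\mcN(a)$, with $k = \su_\mcN(a/b)$ minimal. Clearly $k \geq 1$.
If $k > 1$, choose $b'$ extending $b$ with $\su_\mcN(a/b') = k-1$ and let $a' = \cb(a/b')$. By minimality $a' \subseteq \acl_\mcN(a)$, so the Lascar equality gives $\su_\mcN(a'/b) = 1$.
By minimality again, $a'' = \cb(a'/b) \subseteq a'$. Transitivity gives $a \ind^\mcN_{a''} b$, so $\cb(a/b) \subseteq a'' \subseteq \acl_\mcN(a)$, a contradiction.
Thus $k = 1$. Letting $c$ generate $\cb(a/b)$, we have $\su_\mcN(a/c) = 1$, and neither of $a$ and $c$ is algebraic over the other in $\mcN$.

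We claim that every pair $(a, c)$ of this $\mcN$-type satisfies $a \in \acl(c)$ or $c \in \acl(a)$ in $\mcM$.
Suppose that $a \notin \acl(c)$, and let $a = a_0, a_1, \ldots$ be a Morley sequence over $c$ in $\mcM$.
No term is algebraic over $c$ and the earlier terms. Since $\su_\mcN(a/c) = 1$, it is also a Morley sequence over $c$ in $\mcN$, so $c$ is algebraic over it.
Therefore $J(c) \subseteq \bigcup_i J(a_i)$. By indiscernibility $J(c) \cap J(a_i)$ does not depend on $i$, so $J(c) \subseteq J(a)$, as claimed.

Choose such a pair with $\max(|J(a)|, |J(c)|)$ as large as possible. Suppose that the maximum is $|J(a)|$; the other case is symmetric.
As $c$ has infinitely many $\mcN$-conjugates over $a$, one of them, say $c'$, lies outside $\acl(a)$. By the claim $J(a) \subsetneq J(c')$, contrary to the choice of the pair.
\end{proof}

\begin{lem}\label{notriangle}
The theory of $\mcN$ has no triangle.
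\end{lem}

\begin{proof}
Let $x, y, z$ be a triangle over $e$ in $\mcN$. Among its $\mcN$-conjugates over $e$, choose one for which the largest of $|J(x)|, |J(y)|, |J(z)|$ is as large as possible. Say that it is $|J(x)|$.
Take $\mcN$-conjugates $y_0, \ldots, y_n$ of $y$ over $xe$ which are independent over $xe$ in $\mcN$. They are distinct, and $y_0 \ldots y_n \ind^\mcN_e x$.
By Lemma~\ref{transfer}(ii) we may assume that $y_0 \ldots y_n \ind_e x$ in $\mcM$. If $n$ is large, then some $y' = y_i$ is outside $\acl(e)$.
Choose $z'$ with $xy'z' \equiv^\mcN_e xyz$. We have $J(x) \cap J(y') = J(e) \subseteq J(z')$, and each of $x, y'$ is algebraic over the other together with $z'$.
Hence $J(z') \supseteq J(x) \cup J(y') \supsetneq J(x)$, a contradiction.
\end{proof}

\noindent
This proves part~(i) of Proposition~\ref{propcount}. For part~(ii) we need two constructions.
The first keeps unnecessary coordinates of $\mcM$ from being shared.

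\begin{lem}\label{position}
For all tuples $\bar a, \bar b$ from $M$ there is $\bar b' \equiv^\mcN_{\bar a} \bar b$ such that every subtuple $\bar c$ of $\bar b'$ satisfies
\[
|J(\bar c) \cap J(\bar a)| \leq d \cdot |J_\mcN(\bar c) \cap J_\mcN(\bar a)|.
\]
\end{lem}

\begin{proof}
List $J_\mcN(\bar b) \setminus J_\mcN(\bar a)$ as $p_1, \ldots, p_n$, with smaller coordinates first.
Let $p_k^-$ be the tuple of $\mcN$-coordinates strictly below $p_k$, and let $A_k$ consist of $\bar a$, the members of $J_\mcN(\bar a)$ and $p_1, \ldots, p_{k-1}$.
By Lemma~\ref{coordinates}(iii), $p_k \ind^\mcN_{p_k^-} A_k$.
For $k = 1, \ldots, n$ in turn, use Lemma~\ref{transfer}(ii) to move $\bar b$ and its coordinates by an automorphism of $\mcN$ which fixes $A_k$, so that $p_k \ind_{p_k^-} \bar a$ holds in $\mcM$.
Let $\bar b'$ be the final tuple.

Now $J(p_k) \cap J(\bar a) \subseteq J(p_k^-)$. By induction on $k$, this set is covered by the sets $J(p)$ with $p \in J_\mcN(\bar a)$ and $p \subseteq p_k$.
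Since $J(\bar c)$ is the union of the sets $J(p)$ with $p \in J_\mcN(\bar c)$, it follows that $J(\bar c) \cap J(\bar a)$ is covered by the sets $J(p)$ with $p \in J_\mcN(\bar c) \cap J_\mcN(\bar a)$.
Each of these has at most $d$ members, because $p$ lies in the closure of one element of $M$.
\end{proof}

\begin{lem}\label{grid}
Let $\bar a = (a_1, \ldots, a_k)$ be a tuple from $M$, let $P = J_\mcN(\bar a)$ and let $Q$ be a finite nonempty set. There are tuples $\bar a^g \equiv^\mcN \bar a$, for $g : P \to Q$, such that:
\begin{itemize}
\item[(i)] $a_i^g$ depends only on the restriction of $g$ to $J_\mcN(a_i)$;
\item[(ii)] $|J_\mcN(\bar a^g) \cap J_\mcN(\bar a^{g'})|$ is at most the number of points at which $g$ and $g'$ agree.
\end{itemize}
\end{lem}

\begin{proof}
By induction on $P_0 \subseteq P$ we construct conjugates $(\bar a^g, (p^g)_{p \in P})$ of $(\bar a, (p)_{p \in P})$ in $\mcN$, for $g : P_0 \to Q$.
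We require that $a_i^g$ depends only on the restriction of $g$ to $P_0 \cap J_\mcN(a_i)$, and that $p^g$ and $p'^{g'}$ are the same coordinate if and only if $p = p'$ and $g, g'$ agree on $P_0 \cap J_\mcN(p)$.
For $P_0 = \emptyset$ take $\bar a$ itself.

To add a point $p_0$, let $B$ list the coordinates $p^g$ with $p_0 \not\subseteq p$, together with the entries $a_i^g$ with $p_0 \notin J_\mcN(a_i)$.
The listed coordinates form a downward closed set, so they are exactly the members of $J_\mcN(B)$.
Take $|Q|$ conjugates of the whole configuration over $B$, independent over $B$, and index them by the value at $p_0$.
By Lemma~\ref{coordinates}(iii), different copies share only the coordinates of $B$. So the requirements are preserved, and $P_0 = P$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propcount}{\rm (ii)}]
First, $\rho_{\mcN_1}$ and $\rho_{\mcN_2}$ agree on all tuples. Indeed, the sets $J_\mcN(m)$ have at most $d$ members, so the size of any intersection of them is the least size of an intersection of at most $d+1$ of those sets.
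By inclusion--exclusion, these sizes are determined by the values of $\rho_\mcN$ on tuples of length at most $d+1$, and in turn they determine $\rho_\mcN$.
Write $\rho$ for the common function. It is preserved by $\mcN_1$-elementary maps and by $\mcN_2$-elementary maps.

Let $f$ be a defect concentrated on $C$, and suppose for a contradiction that $|C| > rd^2$.
Choose $\bar a$ with $f(\bar a) \not\equiv^{\mcN_2} \bar a$. Then $C \subseteq J(\bar a)$.
Let $q$ be a large prime, identify $P = J_{\mcN_2}(\bar a)$ with a subset of $\mathbb{F}_q$, and apply Lemma~\ref{grid} to $\mcN_2$ with $Q = \mathbb{F}_q$.
Let $\bar b$ list the distinct entries of the tuples $\bar a^g$. By Lemma~\ref{grid}(i) it has length at most $|\bar a| q^d$.

Each polynomial $g$ over $\mathbb{F}_q$ of degree at most $rd$ determines the positions of $\bar a^g$ in $\bar b$. In any tuple of the same length as $\bar b$, call the subtuple in these positions the {\em $g$-cell}.
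Call such a tuple {\em admissible} if $\rho$ takes the same values on its subtuples as on the corresponding subtuples of $\bar b$.
Distinct polynomials agree in at most $rd$ points, and $|J_{\mcN_2}(\bar c) \cap J_{\mcN_2}(\bar c')| = \rho(\bar c) + \rho(\bar c') - \rho(\bar c \bar c')$.
So in an admissible tuple, the cells of distinct polynomials share at most $rd$ coordinates of $\mcN_2$.

Take an admissible tuple whose $g$-cell has the $\mcN_2$-type of $\bar a$. Apply an automorphism of $\mcN_2$ so that this cell becomes $\bar a$.
By Lemma~\ref{position} we can then apply an automorphism of $\mcN_2$ which fixes $\bar a$, so that every other cell $\bar c$ satisfies $|J(\bar c) \cap J(\bar a)| \leq rd^2$, and hence $C \not\subseteq J(\bar c)$.
Finally apply $f$. The result is admissible. The $\mcN_2$-type of the $g$-cell has changed, while those of all other cells have not.

Starting from $\bar b$, we can therefore change the $\mcN_2$-types of exactly the cells in any prescribed set, one cell at a time.
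There are $q^{rd+1}$ polynomials, so we obtain $2^{q^{rd+1}}$ tuples of length at most $|\bar a| q^d$ with pairwise different types in $\mcM$.
By~(\ref{fewtypes}),
\[
q^{rd+1} \leq \kappa |\bar a|^r q^{rd},
\]
which is false for large $q$. This completes the proof of Proposition~\ref{propcount}, and so of Theorem~\ref{main}.
\end{proof}

\begin{rem}
Homogeneity in a finite relational vocabulary cannot be weakened to $\omega$-categoricity in Theorem~\ref{main}, even for supersimple theories of rank one.
A countable vector space over a finite field with a named nonzero vector has infinitely many reducts \cite{BCS}.
So does the random structure with one relation of each arity, which in addition has trivial dependence.
Our proof gives no bound on the number of reducts in terms of the vocabulary alone, and it says nothing about homogeneous structures which are not simple.
\end{rem}

\end{document}
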